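\documentclass[a4paper,12pt]{article}
\usepackage[english]{babel}
\usepackage[top=3cm,bottom=3cm,left=2.3cm,right=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\mx}{\mathfrak{m}}
\newcommand{\osc}{\operatorname{osc}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

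\begin{document}
\title{Energy solutions to supercritical singular SPDEs:\\ A sharp uniqueness criterion and weak convergence rates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We study the singular SPDE
\begin{equation}\label{SPDE}
\dd u=\big(-\lambda(D)u+B(u)\big)\dd t+\sqrt{2\lambda(D)}\,\dd W,\qquad B(u)=\nabla\cdot(u\,\tau(D)u),
\end{equation}
on the torus, where $W$ is a cylindrical Wiener process and the nonlinearity preserves white noise and has dynamic exponent $z$. We prove that energy solutions are unique in law under the Osgood condition $\int^\infty\lambda(r)r^{-1-z}\dd r=\infty$, for symbols of regular growth. This includes scaling-supercritical equations, such as the Burgers equation with dissipation $|k|^{3/2}/\log|k|$ and the two-dimensional Navier--Stokes vorticity equation with dissipation $|k|/\log|k|$. For the Burgers equation we show that the condition is also necessary.\\
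Finally, we obtain weak convergence rates for the Galerkin approximations, uniformly in time and under the same condition. At criticality they are polynomial for every coupling constant.
\end{abstract}

\section{Introduction}

Solutions are real-valued and have zero mean on $\T^d=\mathbb R^d/\Z^d$. We assume that the symbol $\tau:\Z^d\setminus\{0\}\to\mathbb C^d$ satisfies, for some $z\in(0,2)$ and all real trigonometric polynomials $u$ with zero mean,
\begin{equation}\label{assB}
\tau(-k)=\overline{\tau(k)},\qquad |\tau(k)|\lesssim|k|^{z-1-d/2},\qquad\int_{\T^d}uB(u)=0 .
\end{equation}
The law $\mu$ of mean-zero white noise is then formally invariant. The main examples are the Burgers equation ($d=1$, $\tau=1$, $z=3/2$) and the generalized surface quasi-geostrophic equations ($d=2$, $\tau(k)=ik^\perp|k|^{z-3}$). For $z=1$ the latter is the Navier--Stokes vorticity equation, and $\mu$ is the enstrophy measure. At frequency $r$, white noise has size $r^{d/2}$ and the nonlinearity acts at rate $r^z$. These equations are therefore subcritical if $\lambda(k)/|k|^z\to\infty$, critical if $\lambda(k)\simeq|k|^z$, and \emph{scaling-supercritical} if $\lambda(k)/|k|^z\to0$.

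Energy solutions were introduced in \cite{GoJ14,GJ13}, and they exist far into the supercritical regime. For SDEs with divergence-free distributional drift, supercritical uniqueness results were proved by Gr\"afner and Perkowski \cite{GrP24} and extended by Gr\"afner \cite{Gr24}, who also obtained weak convergence rates; see also \cite{HZ23}. For SPDEs, uniqueness is known in subcritical cases \cite{GP18,GP20,LZ20} and in critical ones, by Gr\"afner's thesis and by \cite{GPP24}, whose introduction describes both. Whether supercritical energy solutions of SPDEs can be unique is posed as an open problem in \cite{GrP24}, with the fractional Burgers equation as the test case.

We show that they can, and for the Burgers equation we determine exactly when. Theorem \ref{thmA} gives well-posedness of \eqref{SPDE} as soon as the ratios of dissipation to nonlinearity, summed over dyadic scales, diverge. Theorem \ref{thmB} says that, for symbols of regular growth,
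\[
\text{energy solutions to the Burgers equation are unique}\iff\sum_{k\ge1}\frac{\lambda(k)}{k^{5/2}}=\infty .
\]
As in \cite{GrP24,Gr24}, the uniqueness proof removes the region where the drift dominates and shows that nothing is lost through the cutoff. Here that region consists of the high frequencies in the Wiener chaos, and the main tool is the commutator estimate of Lemma \ref{commutator}. For the converse we show that the Kolmogorov backward equation has anomalous dissipation, and we turn this into a martingale which the martingale problem does not see. The exponent $3/2$ then appears for a second reason: it is $\pi$ divided by the opening angle $2\pi/3$ of a certain wedge. Remarks \ref{remA} and \ref{remB} discuss related work and the origin of the methods.

\paragraph{Plan of this work}
Section \ref{prelim} contains the setting and the two main theorems, which are proved in Sections \ref{secA} and \ref{secB}. Convergence rates are the subject of Theorem \ref{thmC} in Section \ref{secC}. An estimate for planar Brownian motion is deferred to the appendix.

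\paragraph{Notation}
The symbol $\lesssim$ means an inequality up to a multiplicative constant, and $\simeq$ means that both inequalities hold. Frequencies $k,\ell,m$ range over $\Z^d_0=\Z^d\setminus\{0\}$, and $u_k=\int ue^{-2\pi ik\cdot x}\dd x$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of the complex space $L^2=L^2(\mu)$, and $L^2_0$ for its mean-zero subspace. Dyadic numbers are $1,2,4,\dots$

\section{Preliminaries and main results}\label{prelim}

We assume that $\lambda:\Z^d_0\to(0,\infty)$ is even and polynomially bounded, and that $\lambda(k)\ge\Lambda(|k|)$ for a continuous function $\Lambda:[1,\infty)\to(0,\infty)$ with
\begin{equation}\label{assL}
(s/r)^a\lesssim\frac{\Lambda(s)}{\Lambda(r)}\lesssim(s/r)^b,\quad1\le r\le s,\qquad\text{where }2z-2<a\le b<2\wedge2z .
\end{equation}
The critical exponent $z$ lies strictly between $2z-2$ and $2\wedge2z$. For the Burgers equation with $\lambda(k)=|k|^{2\theta}$, the assumption reduces to the existence condition $\theta>1/2$ of \cite{GJ13}.

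Let $\cC$ be the space of polynomials in finitely many $u_k$. On $\cC$ we define $\partial_k=\partial/\partial u_k$, treating $u_k$ and $u_{-k}$ as independent variables. Its adjoint is $\partial_k^*=u_k-\partial_{-k}$. The polynomials
\[
e_\alpha=\prod_k\frac{(\partial_k^*)^{\alpha_k}}{\sqrt{\alpha_k!}}\,1,\qquad\alpha:\Z_0^d\to\mathbb N_0\text{ with }|\alpha|:=\sum_k\alpha_k<\infty,
\]
span $\cC$ and form an orthonormal basis of $L^2$, in which $\partial_k$ and $\partial_k^*$ have nonnegative entries. We write $\varphi_\alpha=\langle\varphi,e_\alpha\rangle$ and identify functions of $\alpha$ with diagonal operators. The two basic ones are
\[
S_\alpha=\sum_k\alpha_k\lambda(k),\qquad R_\alpha=\Big(\sum_k\alpha_k|k|^2\Big)^{1/2}.
\]
Thus $S=\sum_k\lambda(k)\partial_k^*\partial_k$, and $-S$ generates the linear part of \eqref{SPDE}. Each set $\{\alpha:R_\alpha\le r\}$ is finite. Let $\cH^{\pm1}$ be the completion of $\cC$ under $\|\varphi\|_{\pm1}=\|(1+S)^{\pm1/2}\varphi\|$, and put $\Gamma(\varphi,\psi)=2\sum_k\lambda(k)\partial_k\varphi\,\overline{\partial_k\psi}$.

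The \emph{Galerkin approximation} is \eqref{SPDE} with $B$ replaced by $B^N=\Pi_NB(\Pi_N\,\cdot)$, where $\Pi_N$ projects onto $|k|\le N$. The finite-dimensional vector field $B^N$ is divergence-free and preserves $\int u^2$. Hence solutions are global, $\mu$ is invariant, and the time reversal of the stationary solution solves the same equation with $-B^N$; see \cite{GJ13}. On $\cC$ the generator is $-S+\cG^N$, where $\cG^N=\sum_mB^N_m(u)\partial_m$.

Set $c(k,\ell)=\pi i(k+\ell)\cdot(\tau(k)+\tau(\ell))$. The last condition in \eqref{assB} says that $c(j,k)+c(k,\ell)+c(\ell,j)=0$ if $j+k+\ell=0$. Inserting $u_k=\partial_k^*+\partial_{-k}$ and using this identity gives
\begin{equation}\label{Gplus}
\cG^N=\cG_+^N-(\cG_+^N)^*,\qquad\cG_+^N=\sum_{\substack{k+\ell=m\\|k|,|\ell|,|m|\le N}}2\pi i\,m\cdot\tau(\ell)\,\partial_k^*\partial_\ell^*\partial_m .
\end{equation}
For fixed $\alpha$, the sequence $(\cG^N_+)^*e_\alpha$ is eventually constant, and only finitely many $m$ contribute to $\cG_+^Ne_\alpha$. The term with index $\ell$ is a multiple of some $e_\beta$ with $S_\beta\ge\Lambda(|\ell|)$, and each $\beta$ occurs at most twice. Since $a>2z-2$, we have $\sum_\ell|\tau(\ell)|^2/\Lambda(|\ell|)<\infty$. Therefore
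\[
\cG p:=\lim_{N\to\infty}\cG^Np\quad\text{exists in $\cH^{-1}$ for }p\in\cC,\qquad\sup_N\|\cG^Nu_m\|_{-1}\lesssim|m| .
\]
We put $\cL=-S+\cG$. The matrix $G_{\beta\alpha}=\langle\cG e_\alpha,e_\beta\rangle$ is skew-Hermitian. The matrix of $\cG^N$ is obtained from it by setting to zero some entries, all of which have $R_\alpha\vee R_\beta>N$.

We use the infinite-dimensional version of the solution concept of \cite{GrP24,Gr24}.

\begin{definition}\label{defES}
A process $u$ with continuous paths in the mean-zero distributions on $\T^d$ is an \emph{energy solution} to \eqref{SPDE} if the following holds, with $C=C(\varepsilon,T)$, for all $\varepsilon,\delta,T>0$.
\begin{enumerate}[i.]
\item (Incompressibility.) We have $\operatorname{law}(u(t))\ll\mu$ for all $t$, and for Borel $f$
\[
\PP\Big(\int_0^T|f(u(s))|\dd s>\delta\Big)\le\varepsilon+\frac C\delta\|f\|_{L^1(\mu)} .
\]
\item (Energy estimate.) For $p\in\cC$,
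\[
\PP\Big(\sup_{t\le T}\Big|\int_0^tp(u(s))\dd s\Big|>\delta\Big)\le\varepsilon+\frac C\delta\|p\|_{-1}.
\]
Thus $p\mapsto\int_0^\cdot p(u(s))\dd s$ has a continuous extension $I$ to $\cH^{-1}$, for uniform convergence on compacts in probability (ucp).
\item For real $p\in\cC$, the process $M^p_t=p(u(t))-p(u(0))-I(\cL p)_t$ is a local martingale in the completed filtration $(\cF_t)$ of $u$.
\item Its quadratic variation is $\int_0^t\Gamma(p,p)(u(s))\dd s$.
\end{enumerate}
\end{definition}

By i., $I(f)$ is the ordinary time integral if $f\in L^2$. Our first result is the following.

\begin{theorem}\label{thmA}
Assume \eqref{assB}, \eqref{assL} and
\begin{equation}\label{osgood}
\int_1^\infty\frac{\Lambda(r)}{r^{1+z}}\,\dd r=\infty .
\end{equation}
Then for every initial law that is absolutely continuous with respect to $\mu$ there is an energy solution to \eqref{SPDE}, and it is unique in law. It is a Markov process with invariant measure $\mu$, and it is the limit in law of the Galerkin approximations.
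\end{theorem}

Condition \eqref{osgood} cannot be weakened.

\begin{theorem}\label{thmB}
Let $d=1$, $B(u)=\partial_xu^2$ and $\lambda(k)=\Lambda(|k|)$, where $\Lambda$ satisfies \eqref{assL} with $1<a\le b<2$. Energy solutions with initial law $\mu$ are unique in law if and only if
\[
\sum_{k\ge1}\lambda(k)k^{-5/2}=\infty .
\]
If the series converges, there is a continuum of energy solutions with distinct laws, such that $u(t)\sim\mu$ for every $t$ and $-u(T-\cdot)$ is an energy solution on $[0,T]$ for every $T$.
\end{theorem}

\begin{remark}\label{remA}
Let $\nu>0$ be arbitrary. The Burgers equation with $\lambda(k)=\nu|k|^{3/2}\log(e+|k|)^{-\kappa}$ is supercritical for $\kappa>0$, and it is well-posed exactly for $\kappa\le1$. For $\lambda(k)=\nu|k|^{2\theta}$ with $\theta>1/2$, it is well-posed exactly for $\theta\ge3/4$. The Navier--Stokes vorticity equation is well-posed whenever $\lambda(k)\ge\nu|k|/\log(e+|k|)$. We do not know if \eqref{osgood} is necessary in that case.

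The uniqueness theorem of \cite{GPP24} assumes a bound on the polarization of $B$ which implies
\[
\Big|\int B(f,g)h\Big|\lesssim\big(\|f\|_{\mathcal V}\|g\|_{L^2(\T^d)}+\|f\|_{L^2(\T^d)}\|g\|_{\mathcal V}\big)\|h\|_{\mathcal V},
\]
where $\mathcal V$ is the form domain of $\lambda(D)$. In our examples this fails for supercritical $\lambda$, by scaling. Taking $g$ fixed and $f,h$ highly oscillating, one sees that it also fails whenever $\lambda(k)=o(|k|)$. It fails for the Navier--Stokes equation with $\lambda(k)=\nu|k|$ too, because square integrable vorticity does not give bounded velocity. So Theorem \ref{thmA} also adds the critical Navier--Stokes equation and, for $z<1$, the whole range $z\le2\theta<1$.
\end{remark}

\begin{remark}\label{remB}
The It\^o trick and the existence proof below go back to \cite{GJ13}. The reduction of uniqueness to an injectivity statement on $\cH^1$ is from \cite{GrP24}. Weighted estimates with functions of the chaos degree $|\alpha|$ are used in \cite{GP20,GPP24}. We use functions of $R$ instead, which exposes a cancellation in the transport term in the spirit of DiPerna and Lions \cite{DL89}. Integral conditions of Osgood type are familiar from the regularity theory of slightly supercritical deterministic equations \cite{Tao09,DKSV14}.

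In Section \ref{secB}, pairing the periodic KPZ equation with an independent Brownian bridge is a device from the study of directed polymers on a cylinder, see \cite{DGK23}. Comparing dynamics through Dirichlet energies of a KPZ semigroup is an idea of \cite{QS23}, and changing the law by an orthogonal martingale is due to Jacod and Yor \cite{JY77}. The recent work \cite{Gen26} is closely related to our vanishing viscosity limit. It treats the stationary KPZ fixed point as a weak solution of the inviscid Burgers equation and identifies it through a viscosity defect. We use no result from there, and we claim no priority for the auxiliary facts about the KPZ equation proved in Section \ref{secB}.
\end{remark}

\section{Proof of Theorem \ref{thmA}}\label{secA}

We start with existence, which does not need \eqref{osgood}. Let $\lambda_n\ge\lambda$ be even symbols with a common polynomial bound and $\lambda_n\to\lambda$ pointwise, and let $N_n\to\infty$. We write $S_n$, $\Gamma_n$, $\|\cdot\|_{\pm1,n}$ for the objects defined with $\lambda_n$, and $w^n$ for the stationary Galerkin process with generator $\cL_n=-S_n+\cG^{N_n}$. Note that $\|\cdot\|_{-1,n}\le\|\cdot\|_{-1}$. The second part of the next lemma will be used again in Section \ref{secB}.

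\begin{lemma}\label{limit}
Along a subsequence, $w^n$ converges in law to a stationary energy solution $w$ with $w(0)\sim\mu$. For every $T$, the processes $-w(T-\cdot)$ and $w$ have the same law on $[0,T]$.

Suppose that $p_n\in\cC$ are real, $p_n\to\psi$ in $L^2$, and $\|\cL_np_n-F\|_{-1,n}\to0$ for some $F\in\cH^{-1}$. Then $M_t=\psi(w(t))-\psi(w(0))-I(F)_t$ is a square integrable martingale. The martingales
\[
M^n_t=p_n(w^n(t))-p_n(w^n(0))-\int_0^t\cL_np_n(w^n(s))\dd s
\]
converge to $M$ in finite-dimensional distributions, with uniformly integrable squares. This holds jointly with $w^n\to w$, and jointly for finitely many such sequences.
\end{lemma}

\begin{proof}
Let $f\in\cC$ be real and $p=(1+S_n)^{-1}f$. Adding It\^o's formulas for $w^n$ and its time reversal writes $2\int_0^tS_np(w^n(s))\dd s$ as the sum of a forward and a backward martingale increment. Both have quadratic variation $\int\Gamma_n(p,p)(w^n(s))\dd s$. As $f=p+S_np$, the Burkholder--Davis--Gundy inequality gives, for $q=2$,
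\begin{equation}\label{ito}
\E\Big[\sup_{t\le T}\Big|\int_0^tf(w^n(s))\dd s\Big|^q\Big]^{1/q}\lesssim(T^{1/2}+T)\|f\|_{-1,n}.
\end{equation}
By Gaussian hypercontractivity the same holds for $q=4$ if $f$ has degree at most two. Taking real and imaginary parts of $\cL_nu_m$, we get $\E|w^n_m(t)-w^n_m(s)|^4\lesssim|m|^C|t-s|^2$ for $|t-s|\le1$. So $(w^n)$ is tight in $C(\mathbb R_+,H^{-r}(\T^d))$ for large $r$. A limit $w$ is stationary with marginal $\mu$, inherits the reversal symmetry, and satisfies \eqref{ito} with $q=2$ and $\|f\|_{-1}$. This gives properties i.\ and ii.

For $p,f\in\cC$ consider the continuous functional $Y_t(v)=p(v(t))-p(v(0))-\int_0^tf(v(s))\dd s$. All moments of $Y_t(w^n)$ are bounded in $n$, and by \eqref{ito}
\[
\limsup_n\E|M_t^n-Y_t(w^n)|^2+\E|M_t-Y_t(w)|^2\lesssim_t\|p-\psi\|^2+\|f-F\|_{-1}^2 .
\]
The right hand side can be made arbitrarily small. This proves the asserted convergence, and the martingale property passes to the limit. The constant sequence $p_n=p$ with $F=\cL p$ gives iii. Passing to the limit in the martingale $(M^n)^2-\int_0^\cdot\Gamma_n(p,p)(w^n(s))\dd s$ gives iv.
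\end{proof}

To measure how much dissipation has accumulated up to frequency $r$, we define
\[
\Omega(r)=\int_1^{r\vee1}\Big(1\wedge\frac{\Lambda(s)}{s^z}\Big)\frac{\dd s}s,\qquad\Omega_\alpha=\Omega(R_\alpha).
\]
By \eqref{assL}, $\Lambda$ changes by a bounded factor on dyadic intervals. Hence \eqref{osgood} is equivalent to $\Omega(\infty)=\infty$. The following lemma says that the commutator of $\cG$ with $\Omega$ is controlled by the dissipation, even when $\cG$ itself is not.

\begin{lemma}\label{commutator}
There is $\varepsilon_0>0$ such that for all $\varphi,\psi\in\cH^1$
\[
\sum_{\alpha,\beta}|G_{\beta\alpha}|\,|\Omega_\alpha-\Omega_\beta|\,e^{\varepsilon_0|\Omega_\alpha-\Omega_\beta|}\,|\varphi_\alpha||\psi_\beta|\lesssim\|S^{1/2}\varphi\|\,\|S^{1/2}\psi\| .
\]
\end{lemma}

\begin{proof}
We may assume that $\lambda(k)=\Lambda(|k|)$ and that $\varphi,\psi$ have nonnegative coefficients. By symmetry it suffices to sum over $|\beta|=|\alpha|+1$. Put $\gamma=z-1-d/2$. By \eqref{Gplus}, we may then replace $|G_{\beta\alpha}|$ by the corresponding entry of $\sum_{k+\ell=m}|m||\ell|^\gamma\partial_k^*\partial_\ell^*\partial_m$. For a contributing pair, $\beta$ arises from $\alpha\ne0$ by removing one $m$ and adding $k$ and $\ell$. Consequently
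\begin{equation}\label{jump}
R_\beta^2-R_\alpha^2=-2k\cdot\ell,\qquad R_\alpha^2\le2R_\beta^2,\qquad|k|,|\ell|\le R_\beta .
\end{equation}
For $|k|\le r$ we have $\Lambda(|k|)\gtrsim(|k|/r)^b\Lambda(r)$. Since $b<2$ and $b<2z$, this implies
\begin{equation}\label{basic}
S_\alpha\gtrsim\Lambda(R_\alpha)\quad(\alpha\ne0),\qquad\sum_{|\ell|\le r}\frac{|\ell|^{2\gamma+2}}{\Lambda(|\ell|)}\lesssim\frac{r^{2z}}{\Lambda(r)} .
\end{equation}
For dyadic $r$ let $\varphi^r=1_{r\le R<2r}\,\varphi$, define $\psi^r$ likewise, and let $\tilde\psi^r=1_{r/2\le R<4r}\,\psi$.

\emph{Pairs with $R_\beta\le2R_\alpha$.} Let $r\le R_\alpha<2r$. The exponential factor is bounded, and \eqref{jump} gives $|\Omega_\alpha-\Omega_\beta|\lesssim\Lambda(r)r^{-z-2}|k||\ell|$. By the Cauchy--Schwarz inequality, the contribution of these pairs is at most a constant times
\begin{align*}
&\frac{\Lambda(r)}{r^{z+2}}\sum_{\substack{k+\ell=m\\|\ell|\le4r}}|m||k||\ell|^{\gamma+1}\|\partial_m\varphi^r\|\,\|\partial_k\partial_\ell\tilde\psi^r\|\\
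&\quad\le\frac{\Lambda(r)}{r^{z+2}}\Big(\sum_m|m|^2\|\partial_m\varphi^r\|^2\sum_{|\ell|\le4r}\frac{|\ell|^{2\gamma+2}}{\Lambda(|\ell|)}\Big)^{1/2}\Big(\sum_{k,\ell}|k|^2\Lambda(|\ell|)\|\partial_k\partial_\ell\tilde\psi^r\|^2\Big)^{1/2}\\
&\quad\lesssim\frac{\Lambda(r)^{1/2}}{r^2}\|R\varphi^r\|\,\|RS^{1/2}\tilde\psi^r\|\lesssim\|S^{1/2}\varphi^r\|\,\|S^{1/2}\tilde\psi^r\| ,
\end{align*}
where we used both parts of \eqref{basic}. The sum over $r$ has the required bound.

\emph{Pairs with $R_\beta>2R_\alpha$.} Let $r\le R_\alpha<2r$ and $s\le R_\beta<2s$ with dyadic $r<s$. By \eqref{jump}, $2|k||\ell|\ge\frac34R_\beta^2$, and so $|k|\simeq|\ell|\simeq s$. Summing over such $k,\ell$,
\[
\sum|m||\ell|^\gamma\|\partial_m\varphi^r\|\,\|\partial_k\partial_\ell\psi^s\|\lesssim s^{\gamma+d/2}\|R\varphi^r\|\,s^{-2}\|R^2\psi^s\|\lesssim rs^{z-1}\|\varphi^r\|\,\|\psi^s\| .
\]
Moreover $|\Omega_\alpha-\Omega_\beta|\le\log(2s/r)$, and $|\Omega_\alpha-\Omega_\beta|\lesssim\sum_t\Lambda(t)t^{-z}$ with $t$ dyadic in $[r,s]$. We have $\Lambda(t)\lesssim\Lambda(r)(t/r)^b$ and $\Lambda(t)\lesssim\Lambda(s)(t/s)^a$. Their geometric mean yields
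\[
\frac{rs^{z-1}\Lambda(t)t^{-z}}{\Lambda(r)^{1/2}\Lambda(s)^{1/2}}\lesssim(r/t)^{1-b/2}(t/s)^{1-z+a/2}\le(r/s)^{2\varepsilon_0},
\]
where $2\varepsilon_0:=\min\{1-b/2,\,1-z+a/2\}>0$. By \eqref{basic}, the total contribution is at most a constant times
\[
\sum_{r<s}\log(2s/r)\,(r/s)^{\varepsilon_0}\|S^{1/2}\varphi^r\|\,\|S^{1/2}\psi^s\|,
\]
and Young's convolution inequality completes the proof.
\end{proof}

For a real function $\chi$ of $\alpha$ we set $Q_\chi(\varphi,\psi)=\sum_{\alpha,\beta}|G_{\beta\alpha}||\chi_\alpha-\chi_\beta||\varphi_\alpha||\psi_\beta|$. If $\chi$ has finite support and $\varphi\in\cH^1$, then $\chi\varphi\in\cC$. Since $G$ is skew-Hermitian with columns in $\cH^{-1}$, the following sum converges absolutely and
\begin{equation}\label{flux}
2|\Re\langle\cG\chi\varphi,\varphi\rangle|=\Big|\sum_{\alpha,\beta}G_{\beta\alpha}(\chi_\alpha-\chi_\beta)\varphi_\alpha\overline{\varphi_\beta}\Big|\le Q_\chi(\varphi,\varphi).
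\end{equation}

\begin{lemma}\label{core}
If \eqref{osgood} holds, then $(\zeta-\cL)\cC$ is dense in $\cH^{-1}$ for every $\zeta>0$.
\end{lemma}

\begin{proof}
Suppose that $\varphi\in\cH^1$ satisfies $\langle(\zeta-\cL)p,\varphi\rangle=0$ for all $p\in\cC$. Since $\Omega(\infty)=\infty$, the function $\chi^n=(1-\Omega/n)_+$ has finite support. Taking $p=\chi^n\varphi$, we get from \eqref{flux} and Lemma \ref{commutator}
\[
\sum_\alpha(\zeta+S_\alpha)\chi^n_\alpha|\varphi_\alpha|^2=\Re\langle\cG\chi^n\varphi,\varphi\rangle\lesssim\frac1n\|S^{1/2}\varphi\|^2 .
\]
As $\chi^n\uparrow1$, it follows that $\varphi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $w$ be given by Lemma \ref{limit} with $\lambda_n=\lambda$. If $\eta$ is a probability density with respect to $\mu$, weighting by $\eta(w(0))$ preserves i.--iv. This proves existence.

Define $P_tf(w(0))=\E[f(w(t))\,|\,w(0)]$. The operators $P_t$ are contractions on $L^2$ and $L^\infty$, and are strongly continuous in $t$ on $L^2$. Let $f\in L^2$ be real and $\zeta>0$. By Lemma \ref{core} there are real $p_n\in\cC$ with $(\zeta-\cL)p_n\to f$ in $\cH^{-1}$. Since $\Re\langle(\zeta-\cL)p,p\rangle\ge(\zeta\wedge1)\|p\|_1^2$ on $\cC$, there is $\varphi$ with
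\begin{equation}\label{approx}
p_n\to\varphi\text{ in }\cH^1,\qquad\cL p_n\to\zeta\varphi-f\text{ in }\cH^{-1}.
\end{equation}
Let $u$ be any energy solution. By i.\ and iv., the quadratic variation of $M^{p_n}-M^{p_j}$ tends to zero in probability as $n,j\to\infty$. So $M^{p_n}$ converges in ucp to a continuous local martingale $M$. By i.\ and ii., for each $t$ almost surely
\[
M_t=\varphi(u(t))-\varphi(u(0))-\int_0^t(\zeta\varphi-f)(u(s))\dd s .
\]
For $u=w$ the convergence holds in mean square, so $M$ is a martingale. Conditioning on $w(0)$ gives $\varphi=\int_0^\infty e^{-\zeta t}P_tf\,\dd t$.

Now let $f$ be a bounded continuous function of finitely many modes. Then $\varphi$ is bounded, so $M$ is a martingale for every $u$. For bounded $\cF_s$-measurable $Y$ we deduce
\[
\int_0^\infty e^{-\zeta t}\,\E[Yf(u(s+t))]\dd t=\E[Y\varphi(u(s))]=\int_0^\infty e^{-\zeta t}\,\E[YP_tf(u(s))]\dd t .
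\]
Both integrands are continuous in $t$, and $\zeta$ is arbitrary. Hence $\E[f(u(s+t))\,|\,\cF_s]=P_tf(u(s))$. A monotone class argument extends this to bounded Borel $f$. This proves the Markov property and determines the law of $u$ from that of $u(0)$. By uniqueness, the whole sequence of stationary Galerkin approximations converges. For an initial density $\eta$, convergence follows by approximating $\eta$ in $L^1(\mu)$ by bounded continuous functions.
\end{proof}

We record some consequences, assuming \eqref{osgood}. The family $(P_t)$ is a strongly continuous semigroup on $L^2$, and we denote its generator again by $\cL$. By \eqref{approx}, for each $\varphi$ in its domain there are $p_n\in\cC$ with $p_n\to\varphi$ in $\cH^1$ and $\cL p_n\to\cL\varphi$ in $\cH^{-1}$. Hence $\Re\langle\cL\varphi,\varphi\rangle=-\|S^{1/2}\varphi\|^2$, and for $p\in\cC$
\begin{align}
\|P_tf\|^2+2\int_0^t\|S^{1/2}P_sf\|^2\dd s&=\|f\|^2,\label{energy}\\
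\langle P_tf-f,p\rangle&=-\int_0^t\langle P_sf,(S+\cG)p\rangle\dd s .\label{weak}
\end{align}
These identities hold first for $f$ in the domain, and then for all $f\in L^2$ by density. The arguments used only that $G$ is skew-Hermitian, the upper bounds on $|G_{\beta\alpha}|$, and a stationary solution satisfying \eqref{ito}. So the same statements hold for the Galerkin semigroups $P^N_t$, with $\cG^N$ in place of $\cG$.

\section{Proof of Theorem \ref{thmB}}\label{secB}

If the series diverges, Theorem \ref{thmA} applies. Throughout this section we therefore consider the Burgers equation and assume
\begin{equation}\label{dini}
\sum_{r\text{ dyadic}}\Lambda(r)r^{-3/2}<\infty .
\end{equation}
The notations $S$ and $\cH^{\pm1}$ refer to this $\lambda$. We identify $u$ with its mean-zero primitive $h=\sum_ku_ke^{2\pi ikx}/(2\pi ik)$. Functions of $u$ are viewed as functions on $C(\T)$ that are invariant under adding constants. Under $\mu$, the process $h-h(0)$ is a standard Brownian bridge.

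Our test functions come from the usual stochastic Burgers equation with small viscosity $\nu\in(0,1/4]$. Theorem \ref{thmA} applies to its symbol $\nu|2\pi k|^2$, which dominates $\nu|k|^{3/2}$. Let $P^\nu_t$ be the semigroup and $\cL^\nu=-\nu V+\cG$ the generator, where $V=(2\pi R)^2$. The stationary Galerkin limit of this equation is given by the Cole--Hopf transform \cite{GJ13}, \cite[Section 2.3]{GP18}. That is, for $\mu$-almost every $h$,
\[
P_t^\nu f(h)=\E f(H^h_t),\qquad H_t^h=\nu\log Z_t,\qquad\dd Z=\nu\partial_x^2Z\,\dd t+\sqrt{2/\nu}\,Z\,\dd W,\quad Z_0=e^{h/\nu},
\]
where $W$ is now cylindrical on $L^2(\T)$. We use the same noise for all $h\in C(\T)$. Put
\[
\mx_\nu(h)=\nu\log\int_\T e^{h/\nu},\qquad\mx_0(h)=\lim_{\nu\to0}\mx_\nu(h)=\max h .
\]
These functions are $1$-Lipschitz for the supremum norm. We need two standard properties of the stochastic heat equation. Linearity and positivity \cite{Mu91} give
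\begin{equation}\label{comparison}
\min(h-g)\le H_t^h-H_t^g\le\max(h-g).
\end{equation}
Reversing the time of the noise in the chaos expansion of $\int e^{g/\nu}Z_t$ exchanges $g$ and $h$, so
\begin{equation}\label{duality}
\mx_\nu(H^h_t+g)\quad\text{and}\quad\mx_\nu(H_t^g+h)\quad\text{have the same law.}
\end{equation}
For $\nu\in[0,1/4]$ we define a self-adjoint Hilbert--Schmidt operator on $L_0^2$ by
\[
\cK_\nu\eta(h)=\int\mx_\nu(h+g)\,\eta(g)\,\mu(\dd g)-\text{const},
\]
where the constant makes the mean zero. As $\eta$ has mean zero, we may subtract $\mx_\nu(h)$ from the kernel. This shows that $\|\cK_\nu\eta\|_{L^\infty}\lesssim\|\eta\|_{L^\infty}$, uniformly in $\nu$.

\begin{lemma}\label{intertwine}
For $\nu>0$ we have $P_t^\nu\cK_\nu=\cK_\nu(P^\nu_t)^*$. The operator $\cK_0$ is injective, and thus has dense range in $L^2_0$.
\end{lemma}

\begin{proof}
Let $A(h,g)=\E[\mx_\nu(H_t^h+g)-\mx_\nu(H_t^0)]$. By \eqref{comparison} the integrand is bounded by $\max|h|+\max|g|$. Truncate both terms at $\pm j$, apply \eqref{duality}, and let $j\to\infty$. This shows that $A$ is symmetric. For real $\eta,\eta'\in L^2_0$ we have $\langle P_t^\nu\cK_\nu\eta,\eta'\rangle=\iint A(h,g)\eta(g)\eta'(h)\mu(\dd g)\mu(\dd h)$. So $P_t^\nu\cK_\nu$ is self-adjoint, which is the first claim.

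If $\cK_0\eta=0$, then $\int\max(h+g)\eta(g)\mu(\dd g)$ is the same for all $h\in C(\T)$, by continuity and the full support of the Brownian bridge. Fix distinct $x_0,\dots,x_n\in\T$, replace $h$ by $h-j\operatorname{dist}(\cdot,\{x_0,\dots,x_n\})$, and let $j\to\infty$. We find that $\int\max_i(t_i+g(x_i))\eta(g)\mu(\dd g)$ does not depend on $t\in\mathbb R^{n+1}$. Differentiating in $t_0$ gives
\[
\int1_{\{g(x_i)-g(x_0)<t_0-t_i,\ i=1,\dots,n\}}\,\eta(g)\,\mu(\dd g)=0 .
\]
Hence $\eta$ is orthogonal to all functions of finitely many increments of $g$, and $\eta=0$.
\end{proof}

The regularity of the range of $\cK_\nu$ rests on the following estimate, which is proved in the appendix. Let $\rho^\nu_h$ be the probability measure on $\T$ with density proportional to $e^{h/\nu}$.

\begin{lemma}\label{overlap}
Let $h,g^1,g^2$ be independent with law $\mu$. Uniformly in $\nu\in(0,1/4]$ and in intervals $J\subset\T$ of length $\varepsilon\le1/16$,
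\[
\E\big[\rho^\nu_{h+g^1}(J)\,\rho^\nu_{h+g^2}(J)\big]\lesssim\varepsilon^{3/2}.
\]
\end{lemma}

The next lemma is the only place where \eqref{dini} is used.

\begin{lemma}\label{compact}
The set $\cB=\{\cK_\nu\eta:0\le\nu\le1/4,\ \eta\in L_0^2,\ |\eta|\le1\}$ is relatively compact in $\cH^1$. For bounded $\eta\in L_0^2$, the functions $\varphi_t^\nu=P_t^\nu\cK_\nu\eta$ lie in a fixed multiple of $\cB$, and
\begin{equation}\label{equi}
\lim_{\nu\to0}\|\varphi_0^\nu-\cK_0\eta\|_1=0,\qquad\lim_{t\to0}\sup_\nu\|\varphi_t^\nu-\varphi^\nu_0\|_1=0 .
\end{equation}
\end{lemma}

\begin{proof}
For $\nu>0$, differentiating under the integral gives
\[
\partial_k\cK_\nu\eta(h)=\frac1{2\pi ik}\int_\T e^{2\pi ikx}\sigma_h(\dd x),\qquad\sigma_h=\int\rho_{h+g}^\nu\,\eta(g)\,\mu(\dd g).
\]
Almost surely $h+g$ has a unique maximizer, and $\rho^\nu_{h+g}$ converges weakly to the Dirac mass there as $\nu\to0$. By dominated convergence and closedness of $\partial_k$, both $\cK_\nu$ and $\partial_k\cK_\nu$ are Hilbert--Schmidt operators depending continuously on $\nu\in[0,1/4]$. So $\cB$ and each $\partial_k\cB$ are relatively compact in $L^2$.

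Let $|\eta|\le1$, let $r$ be dyadic and $\varepsilon=1/(16r)$. Parseval's identity for $x\mapsto\sigma_h([x,x+\varepsilon])$ and Lemma \ref{overlap} give
\[
\sum_{r\le|k|<2r}\|\partial_k\cK_\nu\eta\|^2\lesssim\frac1{r^2\varepsilon^2}\int\!\!\int_\T|\sigma_h([x,x+\varepsilon])|^2\,\dd x\,\mu(\dd h)\lesssim r^{-3/2}.
\]
The resulting bound extends to $\nu=0$. By \eqref{dini}, the series $\|S^{1/2}\varphi\|^2=\sum_k\lambda(k)\|\partial_k\varphi\|^2$ converges uniformly on $\cB$. This proves relative compactness in $\cH^1$.

By Lemma \ref{intertwine}, $\varphi_t^\nu=\cK_\nu(P_t^\nu)^*\eta$, and $(P_t^\nu)^*$ is a contraction on $L^\infty$. So $\varphi_t^\nu\in\|\eta\|_{L^\infty}\cB$. Now \eqref{weak} gives $|\langle\varphi_t^\nu-\varphi_0^\nu,e_\alpha\rangle|\le C_\alpha t$, uniformly in $\nu$. On compact subsets of $\cH^1$, convergence of all coefficients implies convergence in norm. This yields \eqref{equi}.
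\end{proof}

Next we show that $P_t^\nu$ does not become an isometry when the viscosity vanishes.

\begin{lemma}\label{irreversible}
For $f(h)=h(1/2)-h(0)$ we have $\liminf_{\nu\to0}\|P_1^\nu f\|<\|f\|=1/2$.
\end{lemma}

\begin{proof}
Suppose not, so that $\|P_t^\nu f\|\to1/2$ for all $t\le1$. We first show that the mode $u_1$ freezes. By \eqref{comparison},
\[
|P_t^\nu f(h)-P^\nu_tf(g)|\le\osc(h-g)\le\tfrac12\|\partial_x(h-g)\|_{L^2(\T)} .
\]
So the Malliavin gradient of $P_t^\nu f$ is bounded by $1/2$, and $\sum_\alpha|\alpha||(P_t^\nu f)_\alpha|^2\le1/4$. Since $P_t^\nu f$ has mean zero,
\[
\sum_{|\alpha|\ge2}|(P_t^\nu f)_\alpha|^2\le\tfrac14-\|P^\nu_tf\|^2\to0 .
\]
Write $f=\sum_kf_ku_k$ and note that $f_1\ne0$. The contraction $P_t^\nu$ and the chaos projections commute with spatial translations, and the $u_k$ lie in mutually orthogonal eigenspaces of the translations. With $c_\nu(t)=\langle P_t^\nu u_1,u_1\rangle$, it follows that
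\[
\|P_t^\nu u_1-c_\nu(t)u_1\|\to0,\qquad|c_\nu(t)|\to1 .
\]
The reflection $h\mapsto h(-\,\cdot)$ commutes with $P_t^\nu$ and sends $u_1$ to $-\overline{u_1}$, so $c_\nu(t)$ is real. By the semigroup property, $c_\nu(t)=c_\nu(t/2)^2+o(1)\to1$. Thus the stationary solution satisfies $\E|u_1(t)-u_1(0)|^2\to0$. As its marginals are Gaussian, the same holds for $u_1^2$. In particular, $(P_t^\nu)^*p\to p$ in $L^2$ for $p\in\{u_1,u_1^2\}$.

For these $p$ and bounded $\eta\in L_0^2$, \eqref{weak} reads
\[
\frac1t\langle\varphi_0^\nu,(P_t^\nu)^*p-p\rangle=-\frac1t\int_0^t\langle\varphi_s^\nu,(\nu V+\cG)p\rangle\dd s .
\]
Letting $\nu\to0$ and then $t\to0$, we obtain from \eqref{equi} that $\langle\cK_0\eta,\cG p\rangle=0$. Now $\cG^Nu_1=B_1^N$ and $\cG^N(u_1^2)=2u_1B^N_1$, and we may replace $\eta$ by $\bar\eta$. Therefore
\begin{equation}\label{frozen}
\lim_N\int\cK_0\eta\;B_1^N\,\dd\mu=\lim_N\int\cK_0\eta\;u_1B_1^N\,\dd\mu=0\qquad\text{for all bounded }\eta\in L_0^2 .
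\end{equation}
Let $\eta\in L^2_0$ be a smooth, compactly supported function of $(u_1,\dots,u_n)$ for some $n$. Then $\eta'=u_1\eta-\partial_{-1}\eta$ is bounded and has mean zero. Since the kernel depends only on $h+g$, Gaussian integration by parts in $g$ shows that $\partial_{-1}\cK_0\eta-\cK_0\eta'$ is constant. Also, $B_1^N$ has mean zero and $\partial_{-1}B_1^N=4\pi iu_2$ for $N\ge2$. Integrating by parts once more,
\[
\int\cK_0\eta\;u_1B_1^N\,\dd\mu=\int\cK_0\eta'\;B_1^N\,\dd\mu+4\pi i\int\cK_0\eta\;u_2\,\dd\mu .
\]
By \eqref{frozen} the last integral vanishes. Such $\eta$ are dense in $L_0^2$, so $\cK_0u_2=0$. This contradicts Lemma \ref{intertwine}.
\end{proof}

Combining the last two lemmas gives anomalous dissipation within a compact subset of $\cH^1$.

\begin{corollary}\label{anomaly}
There are $\nu_n\to0$ and real, uniformly bounded functions $\psi_n$ in the domain of $\cL^{\nu_n}$ such that, for some $\psi$, $F_0$ and $\kappa>0$,
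\[
\psi_n\to\psi\text{ in }\cH^1,\qquad\cL^{\nu_n}\psi_n\to F_0\text{ in }L^2,\qquad\nu_n\|V^{1/2}\psi_n\|^2\to\kappa .
\]
\end{corollary}

\begin{proof}
With $f$ from Lemma \ref{irreversible}, choose $\varepsilon>0$ and $\nu_n\to0$ such that $\|P_1^{\nu_n}f\|\le\|f\|-5\varepsilon$. By Lemma \ref{intertwine} there is a real bounded $\eta\in L_0^2$ with $\|\cK_0\eta-f\|<\varepsilon$. By \eqref{equi} there is $s>0$ such that $f^n=s^{-1}\int_0^s\varphi_t^{\nu_n}\dd t$ satisfies $\|f^n-f\|\le2\varepsilon$ for large $n$. Then $\|f^n\|-\|P_1^{\nu_n}f^n\|\ge\varepsilon$.

By \eqref{energy} there is $t_n\in[0,1]$ such that $\psi_n=P_{t_n}^{\nu_n}f^n$ satisfies $\nu_n\|V^{1/2}\psi_n\|^2\ge\varepsilon^2/2$. Both $\psi_n$ and $\cL^{\nu_n}\psi_n=s^{-1}(\varphi^{\nu_n}_{t_n+s}-\varphi^{\nu_n}_{t_n})$ lie in a fixed multiple of $\cB$. So they are uniformly bounded and converge in $\cH^1$ along a subsequence. Along it, $\nu_n\|V^{1/2}\psi_n\|^2=-\langle\cL^{\nu_n}\psi_n,\psi_n\rangle$ converges too.
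\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
\emph{Step 1: An orthogonal martingale.} Take the objects of Corollary \ref{anomaly} and set $\lambda_n(k)=\lambda(k)+\nu_n|2\pi k|^2$. For fixed $n$, the norms $\|\cdot\|_{\pm1,n}$ are equivalent to those of the symbol $\nu_n|2\pi k|^2$. By the approximation property stated before \eqref{energy}, we can choose real $p_n\in\cC$, and then $N_n\ge n$, with
\[
\|p_n-\psi_n\|_{1,n}+\|\cL^{\nu_n}p_n-\cL^{\nu_n}\psi_n\|_{-1,n}+\|(\cG^{N_n}-\cG)p_n\|_{-1}\le1/n .
\]
Since $\cL_np_n=\cL^{\nu_n}p_n-Sp_n+(\cG^{N_n}-\cG)p_n$, Lemma \ref{limit} applies with $F=F_0-S\psi$. It yields a stationary energy solution $w$ and a martingale $M_t=\psi(w(t))-\psi(w(0))-I(F)_t$ with
\[
\E M_t^2=\lim_n2t\|S_n^{1/2}p_n\|^2=2t\big(\|S^{1/2}\psi\|^2+\kappa\big).
\]
For real $p\in\cC$ only finitely many $\partial_kp$ are nonzero, so $\Gamma_n(p_n,p)\to\Gamma(\psi,p)$ in $L^1(\mu)$. By the joint convergence in Lemma \ref{limit}, $MM^p-\int_0^\cdot\Gamma(\psi,p)(w(s))\dd s$ is a martingale.

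Now consider the martingales $M^q$ of $w$, for real $q\in\cC$ tending to $\psi$ in $\cH^1$. They converge in mean square to a continuous martingale $\tilde M$ with $\E\tilde M_t^2=2t\|S^{1/2}\psi\|^2$. Its bracket with $M^p$ is also $\int_0^\cdot\Gamma(\psi,p)(w(s))\dd s$. So $O=M-\tilde M$ has the properties
\[
OM^p\text{ is a martingale for all real }p\in\cC,\qquad\E O_t^2=2\kappa t>0 .
\]
As a mean square limit of additive functionals of $w$, the process $O$ is itself additive. It is continuous in mean square, so it has a c\`adl\`ag version, and the martingale properties persist in the right-continuous filtration. It differs from $\psi(w(t))$ by a continuous process, so its jumps are bounded by $2\|\psi\|_{L^\infty}$.

For $r\ge0$, stop $O_{r+\cdot}-O_r$ when it leaves $(-L,L)$, and let $Y_r$ be the value of the stopped process at time $1$. By additivity and stationarity, $Y_r=y(w(r+\cdot))$ almost surely, for one bounded Borel function $y$ of paths on $[0,1]$. Fix $L$ so large that $\E|Y_0|>0$. Stopping preserves orthogonality, so
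\begin{equation}\label{orth}
\E[Y_r\,|\,\cF_r]=0,\qquad\E[Y_r(M_t^p-M_s^p)\,|\,\cF_s]=0,\quad r\le s\le t .
\end{equation}

\emph{Step 2: A change of measure.} Let $U$ be bounded and $\cF_r$-measurable with $|UY_r|\le1/2$. By \eqref{orth}, $(1+UY_r)\PP$ is a probability measure which agrees with $\PP$ on $\cF_r$. We claim that $w$ is an energy solution under it. Properties i., ii.\ and iv.\ hold, with the same map $I$, because the density is bounded above and below. For iii.\ we need $\E[UY_r(M^p_t-M_s^p)\,|\,\cF_s]=0$. For $s\le t\le r$ this follows from the first identity in \eqref{orth}, and for $r\le s\le t$ from the second. In the remaining case we split the increment at $r$.

\emph{Step 3: Marginals and time reversal.} Let $Y^-=y(-w(1-\cdot))$. It is $\cF_1$-measurable and has the law of $Y_0$. By \eqref{energy}, the semigroup of $w^n$ contracts $L_0^2$ at rate $\lambda_*=\inf\lambda>0$. So functionals of $w^n$ on $[0,1]$ and on $[r,r+1]$ have correlation at most $e^{-\lambda_*(r-1)}$ in absolute value. This passes to $w$, first for bounded continuous functionals and then by density. Hence $\E|Y^-Y_r|\to(\E|Y_0|)^2$, and we can fix $r\ge1$ with $\E|Y^-Y_r|>0$.

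For small $|\varepsilon|$, the measures $\PP_\varepsilon=(1+\varepsilon Y^-Y_r)\PP$ give $w$ pairwise distinct laws. By Step 2, $w$ is an energy solution under each of them, and its law on $[0,r]$ is unchanged.

Let $T\ge r+1$ and $\hat w=-w(T-\cdot)$, which under $\PP$ has the law of $w$ on $[0,T]$. Then $Y^-=y(\hat w(T-1+\cdot))$, while $Y_r$ depends only on $\hat w$ restricted to $[0,T-1]$. So Step 2 applies to $\hat w$, with the two factors exchanged and $T-1$ in place of $r$. Under $\PP_\varepsilon$, the process $\hat w$ is therefore an energy solution, and the law of $w$ on $[1,T]$ is unchanged. In particular $w(t)\sim\mu$ for all $t$. For $T<r+1$ the reversed process is a time shift of the one for $r+1$, and so it is an energy solution as well.
\end{proof}

\section{Weak convergence rates for the Galerkin approximations}\label{secC}

With exponential weights in place of linear cutoffs, Lemma \ref{commutator} becomes quantitative. The rate is governed by the same function $\Omega$ that appears in the uniqueness proof.

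\begin{theorem}\label{thmC}
Under the assumptions of Theorem \ref{thmA} there is $\varepsilon>0$ with the following property. Let $u$ be the energy solution and $u^N$ the Galerkin approximation, both with initial density $\eta\in L^2(\mu)$. Then for all $N\ge1$ and $f\in L^2$,
\[
\sup_{t\ge0}\big|\E f(u(t))-\E f(u^N(t))\big|\le4e^{-\varepsilon\Omega(N)}\,\|\eta\|\,\|e^{\varepsilon\Omega(R)}f\| .
\]
\end{theorem}

\begin{remark}
The last norm is at most $\|(1+R)^\varepsilon f\|$, which is finite for every polynomial. In the critical case $\Lambda(r)=\nu r^z$ the rate is $N^{-c}$, with $c=c(\nu)>0$ for every $\nu>0$. In the supercritical case $\Lambda(r)=\nu r^z/\log(e+r)$ it is $(\log N)^{-c}$. We do not claim that these rates are optimal.
\end{remark}

\begin{proof}
Let $\omega=e^{2\varepsilon(\Omega\wedge n)}$ with $n\le\infty$. Then
\[
|\omega_\alpha-\omega_\beta|\le2\varepsilon|\Omega_\alpha-\Omega_\beta|\,e^{\varepsilon|\Omega_\alpha-\Omega_\beta|}\sqrt{\omega_\alpha\omega_\beta}.
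\]
By Lemma \ref{commutator} we can fix $\varepsilon\le\varepsilon_0$, independent of $n$, such that
\begin{equation}\label{weighted}
Q_\omega(\varphi,\psi)\le\|(\omega S)^{1/2}\varphi\|\,\|(\omega S)^{1/2}\psi\| .
\end{equation}
We may assume that $E=\|e^{\varepsilon\Omega(R)}f\|^2$ is finite. Let $\varphi_t$ be $P_tf$ or $P_t^Nf$. For $n<\infty$ the weight $\omega$ differs from a constant on a finite set only. So \eqref{energy}, \eqref{weak} and \eqref{flux} give, for almost every $t$,
\[
\frac{\dd}{\dd t}\|\omega^{1/2}\varphi_t\|^2\le-2\|(\omega S)^{1/2}\varphi_t\|^2+Q_\omega(\varphi_t,\varphi_t).
\]
We use \eqref{weighted}, integrate, and let $n\to\infty$. With $\omega=e^{2\varepsilon\Omega}$ from now on,
\begin{equation}\label{apriori}
\|\omega^{1/2}\varphi_t\|^2+\int_0^t\|(\omega S)^{1/2}\varphi_s\|^2\dd s\le E .
\end{equation}
Put $\delta_t=P_tf-P_t^Nf$, $\omega_*=e^{2\varepsilon\Omega(N)}$ and $\chi=(1-\omega/\omega_*)_+$, so that $\chi$ vanishes on $\{R\ge N\}$. By \eqref{weak},
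\[
\frac{\dd}{\dd t}\langle\chi\delta_t,\delta_t\rangle\le-2\Re\langle\cG\chi\delta_t,\delta_t\rangle-2\Re\langle(\cG-\cG^N)\chi\delta_t,P_t^Nf\rangle .
\]
If $\chi_\alpha\ne0$ and the $(\beta,\alpha)$ entry of $\cG-\cG^N$ is nonzero, then $R_\beta>N$, and so $\chi_\alpha=|\chi_\alpha-\chi_\beta|$. The right hand side is thus at most $Q_\chi(\delta_t,\delta_t)+2Q_\chi(\delta_t,P_t^Nf)$. Since $Q_\chi\le Q_\omega/\omega_*$, we get from \eqref{weighted} and \eqref{apriori} that $\langle\chi\delta_t,\delta_t\rangle\le8E/\omega_*$. Finally, $1\le\chi+\omega/\omega_*$ and \eqref{apriori} give $\|\delta_t\|^2\le12E/\omega_*$. The claim follows by pairing $\delta_t$ with $\eta$.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{overlap}]
\emph{Step 1: A wedge estimate.} Let $X=(X^1,X^2)$ be a planar Brownian motion from $0$ with covariance matrix $\left(\begin{smallmatrix}2&1\\1&2\end{smallmatrix}\right)$. For $L\ge1$ set $U^i=\max_{0\le t\le L}\min_{[t,t+1]}X^i$. We claim that
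\begin{equation}\label{soft}
\E\,e^{-(U^1+U^2)/2}\lesssim L^{-3/4}.
\end{equation}
Let $T_j$ be the exit time from $D_j=(-\infty,j)^2$. In coordinates in which $X$ is standard, $D_j$ is a wedge of angle $\arccos(-1/2)=2\pi/3$. From a fixed starting point, the probability of staying in a wedge of angle $\vartheta$ until time $t$ is $O(t^{-\pi/(2\vartheta)})$ \cite{Sp58,DB87}. By scaling, $\PP(T_j>L)\lesssim j^{3/2}L^{-3/4}$ for $j\ge1$.

Put $v(t)=\max_{0\le s\le1}|X_{t+s}-X_t|$. We show that, uniformly in $j$, $x\in D_j$ and $s\ge0$,
\begin{equation}\label{enlarge}
\E_x[e^{v(0)};T_j>s]\lesssim\PP_x(T_{j+1}>s).
\end{equation}
For $s\le2$ the left side is bounded above and the right side is bounded below. Let $s>2$, and let $q_t$ be the density of $X_t-X_0$. Given $X_1=y$, the expectation of $e^{v(0)}$ is $\lesssim e^{|y-x|}$. Since $e^{|y|}q_1(y)\lesssim q_2(y)$, the left side of \eqref{enlarge} is at most a constant times
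\[
\int_{D_j}q_2(y-x)\,\PP_y(T_j>s-2)\,\dd y .
\]
By convexity of $D_j$, a Brownian bridge of duration $2$ between two of its points stays in $D_{j+1}$ with probability bounded below. This proves \eqref{enlarge}. By the strong Markov property, for every stopping time $\sigma$ and $j\ge1$,
\begin{equation}\label{stopped}
\E[e^{v(\sigma)};\sigma\le L<T_j]\lesssim\PP(T_{j+1}>L)\lesssim j^{3/2}L^{-3/4}.
\end{equation}
Fix $j_1,j_2\in\mathbb N_0$ and let $\sigma_i$ be the first time at which $X^i=j_i$. On the event that $\lfloor\max_{[0,L]}X^i\rfloor=j_i$ for $i=1,2$, we have $\sigma_i\le L<T_{j_1+j_2+1}$ and $U^i\ge j_i-v(\sigma_i)$. On this event,
\[
e^{-(U^1+U^2)/2}\le e^{-(j_1+j_2)/2}\big(e^{v(\sigma_1)}+e^{v(\sigma_2)}\big).
\]
Applying \eqref{stopped} and summing over $j_1,j_2$ proves \eqref{soft}.

\emph{Step 2: Rescaling.} By translation invariance, let $J=[0,\varepsilon]$. Put $\delta=\varepsilon\vee\nu^2\le1/16$, $L=1/(8\delta)$ and $Y=(h+g^1,h+g^2)$. Let $U^i_+$ and $U_-^i$ be the functionals of Step 1 evaluated on
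\[
\delta^{-1/2}\big(Y(\delta+\delta t)-Y(\delta)\big)\quad\text{and}\quad\delta^{-1/2}\big(Y(-\delta t)-Y(0)\big),\qquad0\le t\le L+1,
\]
respectively. Set $\Delta^i=(U_+^i+U_-^i)/2-\delta^{-1/2}\osc_{[0,\delta]}Y^i$. There is an interval of length $\delta$ on which $Y^i\ge\max_JY^i+\delta^{1/2}\Delta^i$. Hence
\[
\rho^\nu_{Y^i}(J)\le1\wedge\frac\varepsilon\delta\,e^{-\delta^{1/2}\Delta^i/\nu}\le\frac\varepsilon\delta\,e^{-\Delta^i}.
\]
The second inequality is clear if $\delta=\nu^2$. Otherwise it follows from $\delta=\varepsilon$ and $\delta^{1/2}/\nu\ge1$.

The variables $\Delta^i$ depend only on the increments of $Y$ on $[-1/4,1/4]$. Their law has density at most $2$ with respect to that of the increments of $X$. Under the latter law, the increments on $[0,\delta]$ and on either side of it are independent, and the rescaled oscillations have exponential moments that do not depend on $\delta$. Applying \eqref{soft} on both sides, we conclude that
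\[
\E\big[\rho^\nu_{Y^1}(J)\rho^\nu_{Y^2}(J)\big]\lesssim(\varepsilon/\delta)^2L^{-3/2}\simeq\varepsilon^2\delta^{-1/2}\le\varepsilon^{3/2}.\qedhere
\]
\end{proof}

\begin{thebibliography}{DKSV14}
\bibitem[DB87]{DB87} R.~D. DeBlassie. Exit times from cones in $\mathbb R^n$ of Brownian motion. \emph{Probab. Theory Related Fields} 74 (1987), 1--29.
\bibitem[DGK23]{DGK23} A.~Dunlap, Y.~Gu and T.~Komorowski. Fluctuation exponents of the KPZ equation on a large torus. \emph{Comm. Pure Appl. Math.} 76 (2023).
\bibitem[DKSV14]{DKSV14} M.~Dabkowski, A.~Kiselev, L.~Silvestre and V.~Vicol. Global well-posedness of slightly supercritical active scalar equations. \emph{Anal. PDE} 7 (2014), 43--72.
\bibitem[DL89]{DL89} R.~J. DiPerna and P.-L. Lions. Ordinary differential equations, transport theory and Sobolev spaces. \emph{Invent. Math.} 98 (1989), 511--547.
\bibitem[Gen26]{Gen26} \emph{The infinitesimal generator of the KPZ fixed point.} arXiv:2612.39570, 2026.
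\bibitem[GJ13]{GJ13} M.~Gubinelli and M.~Jara. Regularization by noise and stochastic Burgers equations. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 1 (2013), 325--350.
\bibitem[GoJ14]{GoJ14} P.~Gon\c calves and M.~Jara. Nonlinear fluctuations of weakly asymmetric interacting particle systems. \emph{Arch. Ration. Mech. Anal.} 212 (2014), 597--644.
\bibitem[GP18]{GP18} M.~Gubinelli and N.~Perkowski. Energy solutions of KPZ are unique. \emph{J. Amer. Math. Soc.} 31 (2018), 427--471.
\bibitem[GP20]{GP20} M.~Gubinelli and N.~Perkowski. The infinitesimal generator of the stochastic Burgers equation. \emph{Probab. Theory Related Fields} 178 (2020), 1067--1124.
\bibitem[GPP24]{GPP24} L.~Gr\"afner, N.~Perkowski and S.~Popat. Energy solutions of singular SPDEs on Hilbert spaces with applications to domains with boundary conditions. arXiv:2411.07680, 2024.
\bibitem[Gr24]{Gr24} L.~Gr\"afner. Energy solutions to SDEs with supercritical distributional drift: An extension and weak convergence rates. arXiv preprint, 2024.
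\bibitem[GrP24]{GrP24} L.~Gr\"afner and N.~Perkowski. Weak well-posedness of energy solutions to singular SDEs with supercritical distributional drift. arXiv:2407.09046, 2024.
\bibitem[HZ23]{HZ23} Z.~Hao and X.~Zhang. SDEs with supercritical distributional drifts. arXiv preprint, 2023.
\bibitem[JY77]{JY77} J.~Jacod and M.~Yor. \'Etude des solutions extr\'emales et repr\'esentation int\'egrale des solutions pour certains probl\`emes de martingales. \emph{Z. Wahrsch. Verw. Gebiete} 38 (1977), 83--125.
\bibitem[LZ20]{LZ20} D.~Luo and R.~Zhu. Stochastic mSQG equations with multiplicative transport noises: white noise solutions and scaling limit. arXiv:2004.06927, 2020.
\bibitem[Mu91]{Mu91} C.~Mueller. On the support of solutions to the heat equation with noise. \emph{Stochastics Stochastics Rep.} 37 (1991), 225--245.
\bibitem[QS23]{QS23} J.~Quastel and S.~Sarkar. Convergence of exclusion processes and the KPZ equation to the KPZ fixed point. \emph{J. Amer. Math. Soc.} 36 (2023), 251--289.
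\bibitem[Sp58]{Sp58} F.~Spitzer. Some theorems concerning 2-dimensional Brownian motion. \emph{Trans. Amer. Math. Soc.} 87 (1958), 187--197.
\bibitem[Tao09]{Tao09} T.~Tao. Global regularity for a logarithmically supercritical hyperdissipative Navier--Stokes equation. \emph{Anal. PDE} 2 (2009), 361--366.
\end{thebibliography}
\end{document}
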